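\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfp}{\mathbf{p}}
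\newcommand{\one}{\mathbf{1}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\bsig}{\boldsymbol{\sigma}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\,{:}\,#1\,{:}\,}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{remark}
\newtheorem{expl}[theo]{Example}
\numberwithin{equation}{section}
\begin{document}

\title{The Gromov-Witten Potential of Bielliptic Surfaces}
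\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomme proved that the generating series of GW-invariants of a bielliptic surface with point insertions are quasi-modular. We evaluate these series, and more generally the whole GW-potential: all genera, all curve classes modulo torsion, descendants of all cohomology classes, and all Hodge classes. In each degree over the Albanese curve, the partition function is a finite sum of explicit exponentials, indexed by the elliptic finite-gap solutions of the KdV equation. The surface enters only through a weight $4^r$, $3^r$, $2^r$ or $1$, where $r$ is the number of gaps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}

\subsubsection{Bielliptic surfaces}
We use the notation of Blomme \cite{Bl}. A bielliptic surface is a quotient $S=(E\times F)/G$ of a product of elliptic curves, where $G$ acts freely by translations on $F$ and $E/G\simeq\PP^1$. The seven families fall into types $(a),(b),(c),(d)$, for which the image of $G$ in $GL(H^1(E))$ is generated by a matrix $M$ of order $2,3,4,6$. Accordingly we set
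$$y=\det(1-M)=4,\ 3,\ 2,\ 1.$$
Modulo torsion, $H_2(S,\ZZ)$ has a basis $\sfe,\sff$ proportional to $[E],[F]$, with $\sfe\cdot\sff=1$. The ring $H^*(S,\QQ)$ is generated by $\sff$ and two classes $\alpha,\beta$ of degree $1$, which we scale so that $\alpha\beta=\sfe$.

\subsubsection{The potential}
A general class on $S$ has the form $\brho_k+\bsig_k\sff$, with
$$\brho_k=\rho_k+\alpha\rho_k^\alpha+\beta\rho_k^\beta+\sfe\,\tilde t_k,\qquad
\bsig_k=\sigma_k+\alpha\sigma_k^\alpha+\beta\sigma_k^\beta+\sfe\, t_k .$$
All descendant and Hodge integrals of $S$ are recorded in the partition function
$$Z^S=\exp\sum_{g,n,a,b}\frac{p^aq^b}{n!}\int_{[\overline{\cM}_{g,n}(S,a\sfe+b\sff)]^{\mathrm{vir}}}
e^{\sum_{l\geqslant1}\varepsilon_l\,\mathrm{ch}_{2l-1}(\EE)}\prod_{i=1}^n\sum_{k\geqslant0}\psi_i^k\,\ev_i^*(\brho_k+\bsig_k\sff).$$
In particular, $t_k$ and $\tilde t_k$ are the variables of $\tau_k(\pt)$ and $\tau_k(\sfe)$.

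\subsubsection{Earlier work}
Blomme \cite{Bl} expresses the invariants with point insertions and one $\lambda$-class as sums over pearl diagrams. His main regularity theorem says that
$$F_g^S=\sum_{a,b}\gen{\pt^{g-1}}^S_{g,a\sfe+b\sff}\,p^aq^b$$
is quasi-modular in $p$ and in $q$. He evaluates it for $g=2,3$, and asks in \cite[Section 1.3]{Bl} about descendants and about a closed expression. Since then, Oberdieck and Williams \cite{OW} have stated modularity conjectures for the GW-classes of $S$, and Ab\'anades-Joglar and Eriksson \cite{AE} have treated genus one. The operators of Section \ref{sec-op} are Hamiltonians of the quantum double ramification hierarchy of an elliptic curve, whose primary Hamiltonians were computed by Rossi, Shadrin and Singh \cite{RSS}. Our model is the solution of the GW-theory of an elliptic curve by Okounkov and Pandharipande \cite{OP1,OP2}, put in closed form by Buryak \cite{Bu3}. It is a sum over partitions. For $S$, partitions are replaced by the following objects.

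\subsubsection{Elliptic solitons}
Let $K$ be the completion of the field of Puiseux series in $p$, let $D=p\frac{d}{dp}$, and let $G_k=-\frac{B_k}{2k}+\sum_{n,d\geqslant1}d^{k-1}p^{nd}$. We write the coordinate of the Tate curve $K^*/p^\ZZ$ as $X=e^x$ and use additive notation in $x$. A prime or $\partial$ denotes $X\frac{d}{dX}$, and $\oint$ denotes the constant term in $X$. Put
$$P_0(x)=\frac{X}{(1-X)^2},\qquad P(x)=\sum_{n\in\ZZ}\frac{p^nX}{(1-p^nX)^2}=\wp(x)+2G_2 .$$
An \emph{elliptic soliton} of degree $b=b(u)\geqslant0$ is a function
\begin{equation}\label{eq-sol}
u=\sum_{i=1}^bP(x-x_i),\qquad\text{with distinct $x_i$ such that }\sum_{j\neq i}P'(x_i-x_j)=0\text{ for all }i.
\end{equation}
These are the elliptic solutions of the KdV equation of Airault, McKean and Moser \cite{AMM}; see also \cite{TV}. The KdV densities are the differential polynomials without constant term defined by
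\begin{equation}\label{eq-lenard}
h_{-1}=u,\qquad(2k+3)\,\partial h_k=\left(2u\partial+u'-\tfrac14\partial^3\right)h_{k-1}.
\end{equation}
On a soliton they take the form $h_k(u)=I_k(u)+\sum_ic_{k,i}P(x-x_i)$ with constant coefficients (Lemma \ref{lem-flows}). This defines $I_k(u)\in K$, and we put $\tI_k(u)=\sum_ic_{k-1,i}$. The \emph{number of gaps} $r(u)$ is the dimension of the span of the $\partial h_k(u)$. Two solitons are in the same \emph{class} if they have the same degree and the same $I_k$. We will see that each degree has finitely many classes, and that $r$ and $\tI_k$ only depend on the class.

\subsection{Results}

\subsubsection{Insertions supported on a fiber}
We start with the descendants of $\pt$ and $\sfe$.

\begin{theoA}
For every bielliptic surface, when all variables except $p,q,t_k,\tilde t_k$ are set to zero,
$$Z^S=\sum_{[u]}y^{r(u)}q^{b(u)}\exp\sum_{k\geqslant0}\left(t_kI_k(u)+\tilde t_k\tI_k(u)\right),$$
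where the sum is over the classes of elliptic solitons.
\end{theoA}

In particular, Blomme's quasi-modular forms are given for all genera by
\begin{equation}\label{eq-Fg}
\sum_{g\geqslant1}F_g^S\,\frac{t^{g-1}}{(g-1)!}=\log\sum_{[u]}y^{r(u)}q^{b(u)}\exp\left(\frac t2\oint u^2\right).
\end{equation}
So the disconnected invariants of a fixed degree $b$, summed over $a$, satisfy a linear recurrence in the genus, which is the same for the seven families.

\subsubsection{The full potential}
The same data determine all other invariants. For $m\in\ZZ$ let
$$e_m=\frac{\Gamma(3/2)}{\Gamma(m+3/2)}\,\zeta^{m+1/2},\qquad
\Delta=\exp\sum_{l\geqslant1}\varepsilon_l\frac{B_{2l}}{(2l)!}\,\mathsf z^{2l-1},\quad\text{where }\mathsf z\,e_m=e_{m+1}.$$
Attach to a soliton the two series
$$A_u(\zeta;p)=-e_0+\sum_{k\geqslant0}(-1)^{k+1}I_k(u)\,e_{-k-2},\qquad B_u(\zeta;p)=\sum_{k\geqslant0}(-1)^{k+1}\tI_k(u)\,e_{-k-1}.$$
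Let $\Theta(\zeta)$ and $\Sigma(\zeta)$ be power series with indeterminate coefficients. By Taylor expansion we define
\begin{equation}\label{eq-param}
A=\Delta\left[A_u(\zeta+\Theta;pe^{\Sigma})\right],\qquad
B=\Delta\left[B_u(\zeta+\Theta;pe^{\Sigma})-\Sigma\,A_u(\zeta+\Theta;pe^{\Sigma})\right].
\end{equation}

\begin{theoB}
For each class $[u]$ there are an invertible formal change of variables $(\Theta,\Sigma)\mapsto(\rho,\sigma)$ and a series $\cW_u(\rho,\sigma;\varepsilon)$ such that the series \eqref{eq-param} are
\begin{equation}\label{eq-AB}
A=-e_0+\sum_{k\geqslant0}\left(\rho_ke_{k-1}+(-1)^{k+1}\frac{\partial\cW_u}{\partial\sigma_k}e_{-k-2}\right),\quad
B=\sum_{k\geqslant0}\left(\sigma_ke_k+(-1)^{k+1}\frac{\partial\cW_u}{\partial\rho_k}e_{-k-1}\right).
\end{equation}
For every bielliptic surface, the full partition function is
$$Z^S=\sum_{[u]}y^{r(u)}q^{b(u)}\exp\int_S\sff\cdot\cW_u(\brho,\bsig;\varepsilon).$$
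\end{theoB}

Equation \eqref{eq-AB} determines $\cW_u$ up to a term independent of $\rho$ and $\sigma$, which does not affect the integral.

\subsubsection{Method}
Blomme's degeneration writes $Z^S$ as a trace of commuting operators, and we have to find their spectrum. We do this by degenerating the other elliptic curve in an equivariant geometry, which brings in the quantum KdV hierarchy of Buryak and Rossi \cite{BR}. We identify generating series of its Hamiltonians with cluster integrals of a gas of points on a circle. When the equivariant parameter tends to $0$, these points settle at the poles of solitons. The Virasoro constraints of $E\times\PP^1$ then give the dependence on the remaining variables. They are not used for Theorem A.

Several ideas are borrowed. Spectra are obtained from equivariant limits in \cite{AO}. Screening operators are used to describe quantum integrals of motion in \cite{FF,Lit}. Action-angle variables for KdV are classical \cite{KP}, and are applied to another quantization of KdV in \cite{DKPS}. Writing a potential as a Lagrangian subspace, as in \eqref{eq-AB}, is due to Givental \cite{Gi}.

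\subsection{Possible directions}
We do not separate curve classes which differ by torsion, and we do not compute the GW-classes on $\overline{\cM}_{g,n}$. The quasi-modularity in $q$ is not visible on our formula and we do not reprove it. Through \eqref{eq-Fg} it becomes a statement about moments of solitons, for which a direct explanation would be welcome.

\subsection{Organization of the paper}
Section \ref{sec-op} reduces the problem to a spectrum. Section \ref{sec-kdv} is about the quantum KdV hierarchy, and Section \ref{sec-sol} about its classical limit and solitons. Theorem A is proved in Section \ref{sec-spec}. Section \ref{sec-full} proves Theorem B and gives examples.

\section{Descendant operators}\label{sec-op}

\subsection{The degeneration formula}
By \cite[Section 2.4]{Bl}, $S$ degenerates to a cycle of arbitrarily many ruled surfaces over an elliptic curve $\tE$, each deformation equivalent to $Y=\tE\times\PP^1$. The double curves have class $\sfe$, the class $\sff$ specializes to the pull-back of $\pt\in H^2(\tE)$, and going around the cycle acts on $H^1(\tE)$ by $M$.

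Let $\cF=\bigoplus_b\cF_b$ be the Fock space for the relations $[\mathfrak p_j(\gamma),\mathfrak p_{-j}(\gamma')]=j\int\gamma\gamma'$, with $\gamma,\gamma'\in H^*(\tE,\CC)$. The space $\cF_b$ has a basis of cohomology-weighted partitions of $b$, and is the space of relative conditions of degree $b$. Let $\cT$ be the free supercommutative algebra on symbols $\tau_k(\gamma)$, linear in $\gamma$. The symbol stands for the $k$-th descendant of the push-forward of $\gamma$ from a fiber $\tE\times\{*\}$.

Invariants of $Y$ are disconnected, summed over the genus, and weighted by $p^a$, where $a$ is the degree over $\tE$. They include a \emph{background}: the class $\exp\sum\varepsilon_l\mathrm{ch}_{2l-1}(\EE)$ and the exponential of the insertion $\sum\psi^k(\rho_k+\sigma_k\pt)$ pulled back from $\tE$. They lie in the local ring $\cO=\CC[[p,\rho,\sigma,\varepsilon]]$. We fix the degree $b$ over $\PP^1$ and consider:
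\begin{itemize}
\item the absolute invariant $\gen{f}$ of $f\in\cT$;
\item the vector $\Omega\in\cF_b\otimes\cO$ of invariants relative to one fiber, with no insertion from $\cT$;
\item the operator $T_k(\gamma)$ on $\cF_b\otimes\cO$ of invariants relative to two fibers, with one insertion $\tau_k(\gamma)$.
\end{itemize}
We apply the degeneration formula \cite{Li,KLR}. The operator with no insertion is idempotent and is the identity modulo the maximal ideal, so it is the identity. Two insertions can be separated in either order, so the $T_k(\gamma)$ supercommute. Finally,
\begin{equation}\label{eq-frob}
\gen{ff'}=\left(f(T)\Omega,\,f'(T)\Omega\right)
\end{equation}
for the natural perfect pairing on $\cF_b$, and when the odd variables of $Z^S$ vanish,
\begin{equation}\label{eq-trace}
Z^S=\sum_bq^b\str_{\cF_b}\left(Me^{\mathsf T}\right),\qquad\mathsf T=\sum_kt_kT_k(\pt)+\tilde t_kT_k(1).
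\end{equation}

\subsection{Block decomposition}
The maps with $a=0$ are parametrized by $\tE$ times the relative maps to $\PP^1$, with obstruction bundle $\EE^\vee$. The point condition on $\PP^1$ turns the relative virtual class into a double ramification cycle. Hence, modulo the maximal ideal of $\cO$, we have $\Omega=\mathfrak p_{-1}(1)^b/b!$ and
\begin{equation}\label{eq-T0}
T_k(\gamma)=\sum_{g+n=k+2}\frac1{n!}\sum_{j_1+\dots+j_n=0}\left(\int_{\DR_g(0,j_1,\dots,j_n)}(-1)^g\lambda_g\psi_0^k\right)\no{\mathfrak p_{j_1}\cdots\mathfrak p_{j_n}}(\mathrm{diag}_*\gamma).
\end{equation}
By \cite{Bu1}, replacing $\mathfrak p_j$ by the $j$-th Fourier coefficient of $u$ in this sum gives $\oint h_k$. In particular, the integral for $n=2$ is $\kappa_kj_1^{2k}$, with $\kappa_k=(-1/4)^k/(2k+1)!!$.

The next lemma is a standard triangularity argument; compare \cite{LQW,MP}.

\begin{lem}\label{lem-cyclic}
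There are $f_1,\dots,f_N\in\cT$ such that the $f_i(T)\Omega$ are a basis of $\cF_b\otimes\cO$.
\end{lem}

\begin{proof}
We may work modulo the maximal ideal. The operator \eqref{eq-T0} lowers the number of parts by at most $k$. The only term which achieves $k$ merges $k+1$ parts and multiplies their weights with $\gamma$. Call the part $(1,1)$ trivial, and let $\mu$ have non-trivial parts $(w_i,\gamma_i)$. Then $\prod T_{w_i-1}(\gamma_i)\Omega$ is a non-zero multiple of $\mu$, plus partitions with more parts, plus partitions with as many parts and fewer non-trivial ones. By induction these vectors span.
\end{proof}

We write a partition as $\bfm=(m_w)_{w\geqslant1}$, with size $|\bfm|=\sum wm_w$ and support $W=\{w:m_w>0\}$.

\begin{prop}\label{prop-blocks}
There is a decomposition $\cF_b\otimes\cO=\bigoplus_{|\bfm|=b}\cF^\bfm$, stable under all $T_k(\gamma)$, such that $T_k(1)$ has the single eigenvalue $\kappa_k\sum m_ww^{2k+1}$ on $\cF^\bfm$ modulo the maximal ideal. The module $\cF^\bfm$ is free over the exterior algebra on the $T_k(\gamma)$ with $\gamma\in H^1(\tE)$ and $k<|W|$. Its quotient $\overline{\cF}{}^\bfm$ by the images of these operators has rank $\prod_{w\in W}m_w$, and
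$$\str_{\cF^\bfm}\left(Me^{\mathsf T}\right)=y^{|W|}\tr_{\overline{\cF}{}^\bfm}\left(e^{\mathsf T}\right).$$
\end{prop}

\begin{proof}
Give $\mathfrak p_j(\gamma)$ the degree $\deg_\RR\gamma-1$. The terms of \eqref{eq-T0} have degree $\deg_\RR\gamma+n-2$. The lowest one is $\kappa_k\sum_ww^{2k+1}D_w(\gamma)$, where $D_w(\gamma)$ is the derivation $\mathfrak p_{-w}(\gamma')\mapsto\mathfrak p_{-w}(\gamma\gamma')$. This gives the eigenvalues of the $T_k(1)$. They separate partitions, so Hensel's lemma gives the decomposition. Modulo the maximal ideal, the associated graded of $\cF^\bfm$ is $\bigotimes_{w\in W}\Sym^{m_w}H^*(\tE)$.

For $m\geqslant1$, the space $\Sym^mH^*(\tE)$ has dimension $4m$, and the product of the two odd derivations has rank at least $m$ on it. The supertrace of $M$ on it is $my$, since
$$\frac{\det(1-Mx)}{(1-x)^2}=1+\frac{yx}{(1-x)^2}.$$
The matrix $(\kappa_kw^{2k+1})_{k<|W|,\,w\in W}$ is invertible. So the top element of the exterior algebra has rank at least $\prod m_w$ on a space of dimension $4^{|W|}\prod m_w$. This forces freeness, first modulo the maximal ideal and then over $\cO$.

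Filtering by powers of the augmentation ideal gives $\str_{\cF^\bfm}(Me^{\mathsf T})=y^{|W|}\str_{\overline{\cF}{}^\bfm}(Me^{\mathsf T})$. For $\mathsf T=0$ this shows that the supertrace of $M$ on $\overline{\cF}{}^\bfm$ equals the rank. Since $M$ times the parity has finite order, it is the identity there.
\end{proof}

\section{The quantum KdV hierarchy}\label{sec-kdv}

\subsection{The Hamiltonians}
Let $u(x)=\sum_ju_je^{jx}$ with $[u_j,u_{-j}]=js$. These operators act on $\cB=\CC[u_{-1},u_{-2},\dots]=\bigoplus_a\cB_a$, where $u_{-j}$ has degree $j$ and $u_0$ is a scalar. Put $\EE^\vee(s)=\sum_i(-1)^i\lambda_is^{g-i}$ and
$$\hH_k=\sum_{g,n\geqslant0}\frac1{n!}\sum_{j_1+\dots+j_n=0}\left(\int_{\DR_g(0,j_1,\dots,j_n)}\EE^\vee(s)\,\psi_0^k\right)\no{u_{j_1}\cdots u_{j_n}},\qquad\hH_{-1}=u_0,\quad\hH_{-2}=1.$$
We use the following facts from \cite{Bu1,BR}.
\begin{itemize}
\item The $\hH_k$ commute, and $\partial\hH_k/\partial u_0=\hH_{k-1}$.
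\item At $s=0$ we have $\hH_k=\oint h_k$.
\item Up to a scalar, $\hH_1=\oint\no{\frac16u^3-\frac1{24}uu''}$.
\end{itemize}
Moreover, $\DR_g$ is a polynomial of degree at most $2g$ in the $j_i$ \cite{Sp}.

For $w\geqslant1$ set
$$\hH[w]=\sum_{k\geqslant-2}(w/s)^{k+2}\hH_k.$$
Write $U=u/s$. An operator is \emph{local of charge $w$} if it has the form $\sum_{i\geqslant i_0}s^{-i/2}\oint\no{e^{wU}\phi_i}$, where $\phi_i\in\CC[U',U'',\dots]$ has differential degree at most $i$ plus a constant. By the dimension constraint, the genus $g$ part of $\hH[w]$ is $s^{-g}\oint\no{e^{wU}\phi}$ with $\phi$ of degree at most $2g$, and $\phi=1$ for $g=0$. So $\hH[w]$ is local of charge $w$. The following is a variant of the uniqueness lemma used in \cite{Bu2}.

\begin{lem}\label{lem-unique}
A local operator of charge $w$ which commutes with $\hH_1$ lies in $\CC((s^{-1/2}))\,\hH[w]$.
\end{lem}

\begin{proof}
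Subtracting a multiple of $\hH[w]$, we may assume that there is no term of differential degree $0$. By Wick's formula, $s^{-2}[\,\cdot\,,\hH_1]=\cX+s^{-1}\cX'$. Here $\cX$ is the flow $\dot U=UU'$, which raises the degree by $1$. The operator $\cX'$ comes from $uu''$ and from double contractions, and raises it by at most $3$.

Suppose that there is a non-zero term $s^{-i/2}\oint\no{e^{wU}\phi}$ with $\phi$ homogeneous of degree $d$. Choose one with $i-d$ minimal, and then with $i$ minimal. Nothing can cancel its image under $\cX$, so this image is zero. Hence the variational derivative $\phi_*$ of $\oint e^{wU}\phi$ is killed by $\cX-U\partial$. This derivation kills $U$. For $j\geqslant1$ it sends $U^{(j)}$ to a positive multiple of $U'U^{(j)}$ plus a polynomial in lower derivatives. Looking at the highest monomial in lexicographic order, we see that $\phi_*$ contains no derivative. As $d>0$ we get $\phi_*=0$, so $w\oint e^{wU}\phi=\oint\phi_*=0$, a contradiction.
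\end{proof}

\subsection{A gas on the circle}
Let $V(x)=\no{e^{u(x)/s}}$. When the real parts of the $x_i$ increase,
\begin{equation}\label{eq-VV}
V(x_1)\cdots V(x_w)=\no{e^{\Phi/s}},\qquad\Phi(x;u)=\sum_{i<j}P_0(x_i-x_j)+\sum_iu(x_i).
\end{equation}
We have $P_0(\ii\theta)=-1/(4\sin^2\frac\theta2)$. So for real $s>0$ the operator
$$\sfC_w=\frac1{w!}\int_{(\ii\RR/2\pi\ii\ZZ)^w}\no{e^{\Phi/s}}\prod_i\frac{dx_i}{2\pi\ii}$$
is well defined and analytic in $s$, and its integrand vanishes to infinite order on the diagonals.

\begin{prop}\label{prop-gas}
For large $s$, the matrix coefficients of $\sfC_w$ are convergent Laurent series in $s^{-1/2}$. There are $c_w\in\CC((s^{-1/2}))$ such that
$$\sum_{w\geqslant0}\sfC_wz^w=\exp\sum_{w\geqslant1}c_w\hH[w]z^w.$$
In particular, $\sfC_w$ commutes with all $\hH_k$.
\end{prop}

\begin{proof}
\textbf{Step 1: commutation.} Using $\sum_{0<i<j}i(j-i)=(j^3-j)/6$, Wick's formula gives
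$$[\hH_1,V]=-\no{\left(uu'-\tfrac1{12}u'\right)V}=-s\,\partial\no{\left(u-s-\tfrac1{12}\right)V}.$$
So the commutator of $\hH_1$ with \eqref{eq-VV} is a sum of derivatives in the $x_i$, and $\hH_1$ commutes with $\sfC_w$. Let $O_w$ be the coefficient of $z^w$ in $\log\sum\sfC_wz^w$. By Lemma \ref{lem-unique}, it remains to show that $O_w$ is local of charge $w$, with a convergent expansion. This is a form of Mayer's cluster expansion.

\textbf{Step 2: moving the contours.} For a surjection $\ell:\{1,\dots,w\}\to\{1,\dots,r\}$, let $\sfC_\ell$ be the integral of $\no{e^{\Phi/s}}\prod\frac{dx_i}{2\pi\ii}$ over $x_i=\ii\theta_i+\ell(i)$. By \eqref{eq-VV},
$$O_w=\frac1{w!}\sum_\ell\frac{(-1)^{r-1}}r\,\sfC_\ell.$$
Let $\delta=s^{-1/2}$ be small, and let $\varphi\geqslant0$ be a smooth even function supported in $(-1,1)$ with $\varphi(0)=1$. Deform the contour linearly to
$$x_i=\ii\theta_i+c\,\delta\sum_j\varphi\left(\frac{\theta_i-\theta_j}\delta\right)\mathrm{sgn}\left(\ell(i)-\ell(j)\right),$$
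where $c>0$ is small and independent of $\delta$. If $\theta_i=\theta_j$ and $\ell(i)<\ell(j)$, then $\mathrm{Re}\,x_i<\mathrm{Re}\,x_j$ throughout. If $\ell(i)=\ell(j)$, then $|\mathrm{Re}(x_i-x_j)|\leqslant\frac12|\theta_i-\theta_j|$ throughout, so the integrand still vanishes to infinite order at collisions. By Stokes' theorem, $\sfC_\ell$ is unchanged.

\textbf{Step 3: cancellation.} Suppose that the $\theta_i$ split into two groups at distance more than $\delta$. The new integrand then depends on $\ell$ only through the ordered partitions which it induces on the two groups, say with $r_1,r_2\geqslant1$ blocks. The sum of $(-1)^{r-1}/r$ over the $\ell$ inducing them is the coefficient of $Y_1^{r_1}Y_2^{r_2}$ in $\log(1+Y_1+Y_2+Y_1Y_2)$, which is zero.

Hence $O_w$ is an integral over $x_i=x+\delta\xi_i$, where $x$ runs over the circle and $\xi$ over a compact chain independent of $\delta$. We have $P_0(\delta\xi)/s=\xi^{-2}+O(\delta^2)$ with holomorphic remainder, and $U(x_i)=\sum_d\delta^d\xi_i^dU^{(d)}(x)/d!$. Expanding in $\delta$ proves the claim.
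\end{proof}

\subsection{Normal form}
From now on $u_0=0$. Let $\cR$ be the ring of all formal series in the $u_j$. A monomial $\prod u_{j_i}$ has \emph{positive weight} $\sum_{j_i>0}j_i$, \emph{negative weight} $\sum_{j_i<0}|j_i|$, and \emph{momentum} $\sum j_i$. Let $\cR_d$ be the part of momentum $d$. Normal ordering embeds $\bigoplus_d\cR_d[[s]]$ as an algebra of operators on $\cB\otimes\CC((s))$.

\begin{lem}\label{lem-birkhoff}
This algebra has a continuous automorphism $u_j\mapsto z_j\in\cR_j[[s]]$, tangent to the identity, such that $\hH_k=H_k(J;s)$ is a power series in $s$ and the $J_v=z_{-v}z_v/v$, $v\geqslant1$. The linear part of $H_k(J):=H_k(J;0)$ is $\kappa_k\sum_vv^{2k+1}J_v$.
\end{lem}

\begin{proof}
Give $u_j$ order $1$ and $s$ order $2$. For an integer vector $\bfn$ with finite support, let $\omega_k(\bfn)=\kappa_k\sum n_vv^{2k+1}$. These numbers vanish for all $k$ only if $\bfn=0$. The commutator with the quadratic part of $\hH_k$ multiplies a monomial by $s\omega_k(\bfn)$, where $n_v$ is the exponent of $u_{-v}$ minus that of $u_v$. Consider a monomial of lowest order with $\bfn\neq0$, and let $c_k$ be its coefficient in $\hH_k$. Commutativity gives $\omega_k(\bfn)c_l=\omega_l(\bfn)c_k$. So a single automorphism $\exp(s^{-1}\mathrm{ad}\,\phi)$ removes all such monomials of this order from all the $\hH_k$. We conclude by induction on the order.
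\end{proof}

The vectors $|\bfn\rangle=\prod z_{-v}^{n_v}\cdot1$ form a basis of $\cB\otimes\CC((s))$, on which $J_v$ acts by $sn_v$. The joint spectrum of the $\hH_k$ is simple. Vandermonde's determinant gives the following fact, which we use several times.
\begin{equation}\label{eq-vdm}
\text{On the space spanned by any $r$ of the $J_v$, the series $H_0,\dots,H_{r-1}$ are formal coordinates.}
\end{equation}

\section{Elliptic solitons}\label{sec-sol}

\subsection{The classical limit of the gas}
Fix $w$. For a given cyclic order of the $\theta_i$, the function $\Phi(\ii\theta;0)$ has negative definite Hessian modulo rotation. Its maximum is the regular polygon $x_i=2\pi\ii i/w$. Let $x_i(u)\in\cR$ be the nearby critical point of $\Phi(x;u)$ with $\sum x_i$ fixed, and let $\cS=\Phi(x(u);u)-\Phi(x(0);0)$. With $\partial=\sum ju_j\frac{\partial}{\partial u_j}$, we have
$$\cS=w\sum_{w|j}u_j+O(u^2),\qquad\frac{\partial\cS}{\partial u_j}=\sum_ie^{jx_i},\qquad\partial\cS=\sum_i\frac{\partial\Phi}{\partial x_i}.$$
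So the ring $\cC=\cR/(\partial\cS)$ parametrizes the functions
\begin{equation}\label{eq-ring}
\tilde u=u+\sum_{i=1}^wP_0(x-x_i)\quad\text{ such that }\quad\frac{\partial\Phi}{\partial x_i}=\frac12\Res_{x_i}\tilde u^2=0\text{ for all }i,
\end{equation}
with $\sum x_i$ fixed, near $u^*=w^2P_0(wx)$.

For $\phi\in\cR_d[[s]]$, let $\phi^\inn,\phi^\out\in\cR$ be the values of $\phi|_{s=0}$ on the expansions of $\tilde u$ in $|X|<1$ and in $|X|>1$. The first is obtained by adding $j\,\partial\cS/\partial u_{-j}$ to $u_j$ for all $j>0$. The second is obtained by adding $j\,\partial\cS/\partial u_j$ to $u_{-j}$. These substitutions converge because the momentum of $\phi$ is fixed.

For $F\in\cR[[s]]$ with all momenta congruent to $d$ modulo $w$, let $[F]_d$ be the momentum $d$ part of $\no{Fe^{\cS/s}}$. Let $\cN_d$ be the space of these operators. By Laplace's method, as $s\to0^+$ we have an asymptotic expansion of matrix coefficients
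\begin{equation}\label{eq-laplace}
\sfC_w\sim s^{(w-1)/2}e^{\Phi(x(0);0)/s}\,\Lambda_w,\qquad\Lambda_w=[F_0]_0,
\end{equation}
where $F_0$ is a unit. The projection to momentum $0$ comes from the integral over rotations. By Proposition \ref{prop-gas}, $\Lambda_w$ is diagonal in the basis $|\bfn\rangle$. We call its eigenvalues $\Lambda_w(\bfn)$.

\begin{lem}\label{lem-symbol}
The \emph{symbol} $[F]_d\mapsto F/F_0$ is a well-defined injection $\cN_d/s\cN_d\to\cC$. Left and right multiplication by $\phi\in\cR_{d'}[[s]]$ send $\cN_d$ to $\cN_{d+d'}$, and multiply the symbol by $\phi^\inn$ and $\phi^\out$ respectively.
\end{lem}

\begin{proof}
The second statement is Wick's formula. For the first, it suffices to show that the kernel of $F\mapsto[F]_d$ is the image of $\nabla=\partial\cS+s(\partial-d)$. It clearly contains this image.

Give $s$ and $u_{\pm w}$ degree $1$, and every other $u_j$ degree $|j|+1$. The lowest part of $\nabla$ is $w^2(u_w-u_{-w})+s(\partial-d)$. So modulo the image of $\nabla$ we may assume that $F$ does not involve $u_w$. Suppose $[F]_d=0$, and let $F_*$ be the lowest part of $F$. Then $F_*e^{w(u_w+u_{-w})/s}$ has no term of momentum $d$. Let the polynomial $\phi(u_{-w})$ be the coefficient in $F_*$ of a monomial in the other $u_j$. Then almost all Taylor coefficients of $\phi(u_{-w})e^{wu_{-w}/s}$ vanish, so $\phi=0$. Hence $F=0$.
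\end{proof}

Put $\sfa_v=z_{-v}^\inn$ and $\sfb_v=z_v^\out$. The series $\sfb_v$ is $u_v$, plus a polynomial of weight $v$ in $u_1,\dots,u_{v-1}$, plus terms of larger positive weight. The series $\sfa_v$ has the symmetric form. Hence $\cR=\CC[[\sfa,\sfb]]$, and
\begin{equation}\label{eq-weights}
\text{for $j>0$, $u_j$ has weight $\geqslant j$ in the $\sfb_v$ and $u_{-j}$ has weight $\geqslant j$ in the $\sfa_v$.}
\end{equation}
The series $\xi=z_w^\inn$ and $\eta=z_{-w}^\out$ are units, with constant term $w^2$. Let $\one_v$ denote the $v$-th basis vector.

\begin{prop}\label{prop-cross}
In $\cC$ we have $J_v^\inn=J_v^\out$, which we denote by $J_v$. There are series $Q_{vw}(J;s)$ with the following properties, where $Q_{vw}(J)=Q_{vw}(J;0)$.
\begin{enumerate}
\item The series $Q_{ww}/J_w$ and $Q_{vw}$ for $v\neq w$ are units.
\item In $\cC$ we have $z_v^\out=Q_{vw}(J)z_v^\inn$ and $z_{-v}^\inn=Q_{vw}(J)z_{-v}^\out$.
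\item All $\Lambda_w(\bfn)$ are non-zero, and $\Lambda_w(\bfn-\one_v)=Q_{vw}(s\bfn;s)\Lambda_w(\bfn)$ if $n_v>0$.
\item The elements $J_w$ and $z_j^\inn$ for $|j|\neq w$ are formal coordinates on $\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
The first claim is the symbol of $[J_v,\Lambda_w]=0$. In particular $\sfa_w\xi-\sfb_w\eta$ lies in $(\partial\cS)$. It has a non-zero linear term, so it generates this ideal, and $\cC$ is a power series ring.

\textbf{Step 1: shifts.} An operator has \emph{shift} $\mathbf d$ if it sends each $|\bfn\rangle$ to a multiple of $|\bfn-\mathbf d\rangle$. Consider the operators
$$\prod_vz_{-v}^{k_v}\cdot z_w^i\,\Lambda_w\,z_{-w}^{i'}\cdot\prod_vz_v^{l_v},\qquad ii'=0.$$
Each has a shift, and has symbol $\sfa^k\sfb^l\xi^i\eta^{i'}$. For each monomial $\sfa^k\sfb^l$ of momentum $d$ modulo $w$, exactly one of them has momentum $d$. These span $\cN_d$ topologically over $\CC[[s]]$. So an element of $\cN_d$ with shift $\mathbf d$ is a combination of those with shift $\mathbf d$.

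It follows that the symbols of shift $0$ are series in $wJ_w=\sfa_w\xi=\sfb_w\eta$ and the products $\sfa_v\sfb_v$. One of them is $\xi\eta$. For $v\neq w$ it also follows that $z_v^\inn=\varrho_v\sfb_v$ and $z_{-v}^\out=\varrho'_v\sfa_v$, with $\varrho_v,\varrho_v'$ of shift $0$. Computing $J_v$ on both sides gives $\varrho'_v=\varrho_v$.

\textbf{Step 2: $\varrho_v$ is a unit.} It suffices to find a tangent vector to $\cC$ at the origin on which $dz_v^\inn\neq0$. The function $\psi=e^{vx/2}\left(v-w\coth\frac{wx}2\right)$ satisfies $\psi''=(2u^*+v^2/4)\psi$. So $\phi=\psi^2$ is rational in $X$, has double poles without residue at the $x_i$, and satisfies
$$u^*\phi'+(u^*\phi)'-\tfrac14\phi'''=-\tfrac14v^2\phi'.$$
Thus $u^*\phi'$ has no residue at the $x_i$. Hence $\phi'+c\,\partial u^*$ is a first-order deformation of \eqref{eq-ring}, where $c$ is chosen to keep $\sum x_i$ fixed. The term $\partial u^*$ changes $z_v^\inn$ by $vz_v^\inn(0)=0$. For $|X|<1$, the function $u^*$ has only positive modes and $\phi'=v(v+w)^2X^v+O(X^{v+1})$. On such a function, $\partial z_v/\partial u_j$ is $1$ for $j=v$ and $0$ for $j>v$, because it has momentum $v-j$. So $dz_v^\inn=v(v+w)^2\neq0$.

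\textbf{Step 3: conclusion.} The equations $\sfa_v\sfb_v=vJ_v/\varrho_v$ and $\sfa_w\sfb_w=w^2J_w^2/(\xi\eta)$ can be solved by iteration. So every symbol of shift $0$ is a series in $J$. This gives (2), with $Q_{vw}=1/\varrho_v$ and $Q_{ww}=wJ_w/(\xi\eta)$, and also (4).

The symbols of shift $\one_v$, for $v\neq w$, lie in $\CC[[J]]z_v^\inn$. By Lemma \ref{lem-symbol}, an operator with zero symbol is $s$ times an element of $\cN_d$ with the same shift. Successive approximation in $s$ therefore gives
$$\Lambda_wz_v=R_v(J;s)\,z_v\Lambda_w\quad(v\neq w),\qquad z_w\Lambda_wz_{-w}=R_w(J;s)\,\Lambda_w,$$
with $R_v=1/\varrho_v$ and $R_w=\xi\eta$ at $s=0$. Apply the first identity to $|\bfn\rangle$ and the second to $|\bfn-\one_w\rangle$. We get (1) and (3) with $Q_{vw}=R_v(J-s\one_v;s)$ and $Q_{ww}=wJ_w/R_w(J-s\one_w;s)$. The non-vanishing follows from that of $\Lambda_w(0)=F_0|_{u=0}$.
\end{proof}

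\subsection{Analytic continuation}
We now work over $K$. A series $u=\sum_{j\neq0}u_jX^j$ is \emph{small} on an open annulus if $|u_jX^j|<1$ there for all $j$. Every element of $\cR_d$ converges on such a series. The map $u\mapsto(z_j)$, taken at $s=0$, is a bijection from small series to sequences with $|z_jX^j|<1$, and $\oint h_k(u)=H_k(J)$. A soliton is small on every annulus without poles.

If $z_v\neq0$, we call the finite numbers among $|z_vJ_v^i|^{-1/v}$, $i\geqslant0$, the \emph{radii of type $v$}. We say that $u$ is \emph{generic} if finitely many $z_j$ are non-zero and no radius has two types.

\begin{lem}\label{lem-continue}
A generic small series extends meromorphically outwards to all large $|X|$. It has exactly $w$ poles on each radius of type $w$, and no other poles. At each pole, $u-P_0(x-x_i)$ is regular and $\Res u^2=0$. Between two consecutive radii it is small, and across a radius of type $w$ its coordinates change as in Proposition \ref{prop-cross}(2).
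\end{lem}

\begin{proof}
Rescale $X$ so that the first radius is $1$, and let $w$ be its type. Then $|z_w|=1$ and all other $|z_j|<1$. For $|c|=1$, Proposition \ref{prop-cross}(4) gives a $K$-point of $\cC$ with the given $J_w$ and with $z_j^\inn=c^jz_j$ for $|j|\neq w$. At this point $|\xi-w^2|<1$, so by Hensel's lemma we can choose $c$ with $\xi=c^wz_w$. Then $z_j^\inn=c^jz_j$ for all $j$. So the function \eqref{eq-ring} of this point continues $u(cX)$. By \eqref{eq-weights}, its regular part is small up to the next radius. The crossing multiplies $|z_w|$ by $|J_w|$ and preserves $|z_v|$ for the other $v>0$, so we can repeat the argument.
\end{proof}

\subsection{Classes of solitons}
We first recall a fact from \cite{AMM}.

\begin{lem}\label{lem-flows}
On the locus \eqref{eq-sol} we have $h_k(u)=I_k+\sum_ic_{k,i}P(x-x_i)$, where $I_k$ and $c_{k,i}$ are regular functions of the poles. The flows $\dot u=\partial h_k(u)$ are tangent to this locus.
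\end{lem}

\begin{proof}
At a pole, $u=x^{-2}+c+O(x^2)$. The operator in \eqref{eq-lenard} then sends a function with polar part proportional to $x^{-2}$ to one with polar part in the span of $x^{-3}$ and $x^{-1}$. The term $x^{-1}$ is absent from $\partial h_k$, so the first claim follows by induction. The flow is $\dot x_i=-c_{k,i}$. It preserves the equations $\Res_{x_i}u^2=0$, since $u\,\partial h_k$ is a total derivative by \eqref{eq-lenard}.
\end{proof}

\begin{prop}\label{prop-classes}
The classes of solitons of degree $b$ correspond bijectively to the pairs $(\bfm,J)$, where $|\bfm|=b$, $J$ is supported on $W$, $|J_v|<1$, and
\begin{equation}\label{eq-bethe}
Q_v(J):=\prod_{w\in W}Q_{vw}(J)^{m_w}=p^v\qquad(v\in W).
\end{equation}
There are $\prod_{w\in W}m_w$ solutions for each $\bfm$. We have $I_k(u)=H_k(J)$ and $r(u)=|W|$. There are universal constants $\kappa'_k$ such that some member of the class has $|\tI_k(u)-\kappa'_k\sum m_ww^{2k+1}|<1$ for all $k$.
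\end{prop}

\begin{proof}
The series $Q_v$ is $J_v^{m_v}$ times a unit, so the $Q_v^{1/m_v}$ are formal coordinates. This gives the number of solutions, and shows that $|J_v|=|p|^{v/m_v}$. So $J$ determines $\bfm$. By \eqref{eq-vdm}, the $H_k(J)$ determine $J$.

Given a solution, choose a generic small series with these $J_v$, and with $z_{\pm v}=0$ for $v\notin W$. While $|X|$ is multiplied by $|p|^{-1}$, we cross $m_w$ radii of each type $w$. By \eqref{eq-bethe}, $z_j$ is then multiplied by $p^j$. So the continuation is $p$-periodic, and is a soliton of degree $b$. Near a radius of type $w$ it reduces to a translate of $w^2P_0(wx)$. By homogeneity of $h_{k-1}$, each of these $w$ poles contributes $\kappa'_kw^{2k}$ to the reduction of $\tI_k$.

Conversely, let $u$ be a soliton of degree $b$, with coordinates $z_j$ on some annulus. The flow $\partial h_{k-1}$ is the Hamiltonian flow of $\oint h_k$, so it reads
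$$\dot z_{\pm v}=\pm\frac{\partial H_k}{\partial J_v}z_{\pm v}.$$
By \eqref{eq-vdm}, the set of $v$ with $(z_v,z_{-v})\neq(0,0)$ has $r(u)\leqslant b$ elements, and the flows fill the formal neighborhood of $c=1$ in the family $u_c$ with coordinates $c_v^{\pm1}z_{\pm v}$.

Let $\varphi_i$ be a basis of the elliptic functions with a pole of order at most $2b+1$ at the origin and no other pole. By Riemann-Roch, the Wronskian of the functions $\varphi_i,\varphi_i\phi$ vanishes if $\phi$ is elliptic of degree at most $2b$. Conversely, its vanishing implies that $\phi$ is elliptic of degree at most $2b+1$. By Lemma \ref{lem-flows}, the Wronskian of $\phi=u_c$ vanishes formally at $c=1$. It therefore vanishes on a polyannulus where the $|c_v|$ are close to $1$.

Choose $c$ there such that $u_c$ is generic. By Lemma \ref{lem-continue}, $u_c$ is a soliton of degree at most $b$. Exchanging the roles of $u$ and $u_c$ shows that its degree is $b$. Let $m_w$ be its number of radii of type $w$ in a period. Periodicity gives $(Q_v(J)-p^v)z_{\pm v}=0$ for all $v$. If $m_v=0$, then $|Q_v(J)|=1$ and so $z_{\pm v}=0$. If $m_v>0$, then $z_v\neq0$ and \eqref{eq-bethe} holds. Finally, $u$ and $u_c$ have the same $J$.
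\end{proof}

\section{Computation of the spectrum}\label{sec-spec}

\subsection{Localization}
Set $\rho=\varepsilon=0$ and keep the variables $\sigma$. Let $\CC^*$ act on $\PP^1$ with tangent weight $s$ at $0$. Let $\gen{f\,|\,f'}\in\CC[s][[p,\sigma]]$ be the equivariant invariant of $Y$ with $f$ placed over $0$ and $f'$ over $\infty$. At $s=0$ it is $\gen{ff'}$. Virtual localization \cite{GP} gives
\begin{equation}\label{eq-loc}
\gen{f\,|\,f'}=\sum_\mu L_\mu(f)L^\infty_\mu(f'),
\end{equation}
where $\mu$ runs over the $N=\dim\cF_b$ weighted partitions of $b$. They record the covers of $\PP^1$ which join the two fixed fibers. The factors have coefficients in $\CC((1/s))$. Let $\mathsf P$ be the ring of series in $\sigma$ of bounded degree.

\begin{lem}\label{lem-loc}
The coefficient of $p^a$ in $L_\mu(f)$ is a combination, over $\mathsf P((1/s))$, of matrix coefficients of $e^{\sigma\cdot\hH/s}$ on $\cB_a$. The same holds for $L_\mu^\infty$ with $-s$ instead of $s$. If all parts of $\mu$ carry $\pt$, then the combination does not involve $\sigma$, we have $L_\mu(\tau_k(\pt)f)=s\frac{\partial}{\partial\sigma_k}L_\mu(f)$, and up to a non-zero monomial in $s$,
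$$L_\mu(1)=\sum_ap^a\tr_{\cB_a}\Big(e^{\sigma\cdot\hH/s}\prod_i\hH[\mu_i]\Big).$$
\end{lem}

\begin{proof}
A stable vertex over $0$ is a map to $\tE$, weighted by $\EE^\vee(s)/s$. The insertion $\tau_k(\gamma)$ restricts to $s\psi^k\gamma$, so the background is $\exp(\sum\sigma_k\tau_k(\pt)/s)$. A part $(w,\gamma)$ contributes
$$\frac{s\gamma}{s/w-\psi}=\frac sw\sum_{k\geqslant0}(w/s)^{k+2}\tau_k(\gamma).$$
There are at most $b$ unstable vertices, each with at most one marking. They give the dependence on $\mathsf P$. An unstable vertex cannot carry two point classes. So if all parts carry $\pt$, no $\tau_k(\pt)$ lies on such a vertex. If moreover $f=1$, only unmarked univalent ones occur. Each contributes $s/w$, which supplies the term $\hH_{-2}$ of $\hH[w]$.

Now degenerate $\tE$ so that each $\tau_k(\pt)$ lies on its own rational component, relative to two points. The class $\EE^\vee(s)/s$ splits with a factor $s$ at each node. So the relative conditions form $\cB$, and such a component acts by $\hH_k$; compare \cite[Section 1]{OPix}. For general $f$, we attach a chain of rational curves to $\tE$ and leave the other insertions on $\tE$. For the last formula, we use a cycle of rational curves.
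\end{proof}

The variables $\sigma$ allow us to replace the powers $p^v$ by independent variables $p_v$. We write $\bfp^\bfn=\prod p_v^{n_v}$ and $\sfJ_v=sp_v\frac{\partial}{\partial p_v}$.

\begin{lem}\label{lem-refine}
For each partition $\bfm$ of $b$, there is a linear map $\Psi:\cT\to\CC((s))[[p_1,p_2,\dots]]$ such that:
\begin{enumerate}
\item $\Psi(1)=\sum_\bfn\bfp^\bfn\prod_w\Lambda_w(\bfn)^{m_w}$;
\item $\Psi(\tau_k(\pt)f)=H_k(\sfJ;s)\Psi(f)$;
\item $\Psi(f)=\sum_ic_i(f)\Psi(f_i)$ with $c_i(f)\in\CC[[s,p_1,p_2,\dots]]$. At $s=0$ and $p_v=p^v$, the $c_i(f)$ are the coordinates of $f(T)\Omega$ in the basis $f_i(T)\Omega$, with zero background.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf G=(\gen{f_i\,|\,f_j})$. It is invertible at $s=p=\sigma=0$, by \eqref{eq-frob} and Lemma \ref{lem-cyclic}. Since \eqref{eq-loc} has $N$ terms, each $L=L_\mu$ satisfies
\begin{equation}\label{eq-cramer}
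\det\mathsf G\cdot L(f)=\sum_{i,j}\gen{f\,|\,f_j}\,(\mathrm{adj}\,\mathsf G)_{ji}\,L(f_i).
\end{equation}

By Proposition \ref{prop-gas}, $\prod\sfC_w^{m_w}$ is a combination over $\CC((s^{-1/2}))$ of the products $\prod\hH[\mu_i]$ with $|\mu|=b$. Form the corresponding combination of the $L_\mu$ with all parts carrying $\pt$. The matrix coefficients of $\prod\sfC_w^{m_w}$ are analytic for $s>0$, so they are determined by their expansions at infinity. Hence \eqref{eq-laplace}, with its prefactors removed, defines a $\CC(s)$-linear map from their span in $\CC((s^{-1/2}))$ to $\CC((s))$. Extend this map $\CC(s)$-linearly to all of $\CC((s^{-1/2}))$ in any way, and apply it to the coefficients of our combination. The resulting functional $L$ still satisfies \eqref{eq-cramer}, whose coefficients are polynomial in $s$. By Lemma \ref{lem-loc},
$$L(f)=\sum_\bfn\ell_\bfn(f)\,p^{|\bfn|}e^{\sigma\cdot H(s\bfn;s)/s},\qquad\ell_\bfn(f)\in\CC((s)).$$
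Then $\Psi(f)=\sum\ell_\bfn(f)\bfp^\bfn$ satisfies (1) and (2).

We have $H_k(s\bfn;s)/s=\nu_k+\omega_k(\bfn)+O(s)$ for some constants $\nu_k$. The exponentials $e^{\sigma\cdot\omega(\bfn)}$ are linearly independent over $\mathsf P$. So the substitution $p_v=p^ve^{\sigma\cdot\omega(\one_v)}$ embeds $\mathsf P((s))[[p_1,p_2,\dots]]$ in $\CC((s))[[p,\sigma]]$. The image contains $e^{-\sigma\cdot\nu}L(f)$.

It also contains $e^{-2\sigma\cdot\nu}\gen{f\,|\,f'}$. Indeed, by \eqref{eq-loc} and Lemma \ref{lem-loc}, each $p$-coefficient of $\gen{f\,|\,f'}$ is a combination of products of matrix coefficients of the two exponentials. Applying a $\CC(s)$-linear projection $\CC((1/s))\to\CC(s)$ makes the combination rational in $s$. We can then expand at $s=0$ in the eigenbases. By linear independence, the coefficient of each $\bfp^\bfn$ has no pole in $s$.

Therefore \eqref{eq-cramer} holds in $\mathsf P((s))[[p_1,p_2,\dots]]$, after cancelling the powers of $e^{\sigma\cdot\nu}$. Setting $\sigma=0$ in this ring and inverting the determinant gives (3).
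\end{proof}

\subsection{Descendants of the point class}

\begin{prop}\label{prop-spec}
With zero background, the joint spectrum of the $T_k(\pt)$ on $\bigoplus_{|\bfm|=b}\overline{\cF}{}^\bfm\otimes K$ is simple. It consists of the sequences $(I_k(u))_k$, for the classes of degree $b$.
\end{prop}

\begin{proof}
By Propositions \ref{prop-blocks} and \ref{prop-classes}, the number of classes is the dimension of this space, and the eigenvalues on it are those on $\cF_b$. So it suffices to fix a solution of \eqref{eq-bethe} and finitely many $t_k\in\CC$, and to show that $H=\sum t_kH_k$ evaluates there to an eigenvalue of $\sum t_kT_k(\pt)$. Let $\phi(\bfp;\cdot)$ be the characteristic polynomial at $s=0$ of the matrix $c_j\left(\sum t_k\tau_k(\pt)f_i\right)$. At $p_v=p^v$ it is that of $\sum t_kT_k(\pt)$.

\textbf{Step 1: a finite module.} Choose a finite set $W'\supset W$ and put $p_v=0$ outside $W'$. Let $R=\CC[[s,p_v:v\in W']]$, and let $\cM$ be the $R$-span of the $\Psi(f)$. It is finitely generated by Lemma \ref{lem-refine}(3). So it is linearly compact, hence closed for the topology of $s$-adic convergence of each $\bfp$-coefficient. By Lemma \ref{lem-refine}(2) and \eqref{eq-vdm}, it is then stable under all power series in $\sfJ$ and $s$. These act $R$-linearly on $\cM/s\cM$. The Cayley-Hamilton theorem gives
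\begin{equation}\label{eq-CH}
\phi(\bfp;H(\sfJ;s))\,\cM\subset s\cM.
\end{equation}

\textbf{Step 2: an explicit submodule.} Let $\Psi_0$ be the part of $\Psi(1)$ with $\bfn$ supported on $W$. Let $R'$ be the commutative ring of power series in $s$, the $\sfJ_v$ for $v\in W$, and the $p_v$ for $v\in W'\setminus W$. The module $\cM_0=R'\Psi_0$ is free of rank one, because a series in $(J,s)$ which vanishes at every $J=s\bfn$ is zero. By Proposition \ref{prop-cross}(1) and (3), $\Psi(1)$ is a unit of $R'$ times $\Psi_0$, and
$$p_v\Psi_0=\prod_wQ_{vw}(\sfJ;s)^{m_w}\,\Psi_0\qquad(v\in W).$$
The terms with $n_v=0$ vanish on the right, because $J_v$ divides $Q_{vv}$. So $\cM_0$ is an $R$-submodule of $\cM$, stable under power series in $\sfJ$. On $\cM_0/s\cM_0=R'/s$, the variable $p_v$ acts as $Q_v(J)$ for $v\in W$, and $\sfJ_v$ acts as $0$ for $v\notin W$.

\textbf{Step 3: comparison.} By the Artin-Rees lemma, $s^n\cM\cap\cM_0\subset s\cM_0$ for large $n$. So the operator in \eqref{eq-CH} is nilpotent on the domain $R'/s$. This means that $\phi(\bfp;H(J))$ vanishes identically once we put $p_v=Q_v(J)$ for $v\in W$. As $W'$ is arbitrary, the identity holds with all other $p_v$ independent. We evaluate it at our solution of \eqref{eq-bethe} and at $p_v=p^v$.
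\end{proof}

\subsection{Descendants of the fiber class}
We restore the background. By Hensel's lemma, $\bigoplus\overline{\cF}{}^\bfm$ splits over $K[[\rho,\sigma,\varepsilon]]$ into joint eigenlines. We get characters $\chi_u:\cT\to K[[\rho,\sigma,\varepsilon]]$ indexed by the classes. The next lemma turns differential equations for $Y$ into equations for each $\chi_u$. For its statement, we also allow odd classes of $\tE$ in the background, and we let $\cO_K$ be the ring of power series over $K$ in all background variables.

\begin{lem}\label{lem-der}
Suppose that for all $f\in\cT$,
$$\sum_j\partial_j\gen{a_jf}+\gen{\delta f}+\gen{cf}=0.$$
Here the sum is finite, $\partial_j$ is a derivation of $\cO_K$ with the parity of $a_j\in\cT$, $\delta$ is an even $\cO_K$-linear derivation of $\cT\widehat\otimes\cO_K$, and $c\in\cT\widehat\otimes\cO_K$. Then
$$\sum_{\partial_j\text{ even}}\chi_u(a_j)\,\partial_j\chi_u(f)=-\chi_u(\delta f).$$
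The same holds with zero background and $\cO_K=K$.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the ideal of $f\in\cT\widehat\otimes\cO_K$ with $\gen{ff'}=0$ for all $f'$. By \eqref{eq-frob} and Lemma \ref{lem-cyclic}, the quotient by $\mathcal I$ is $\cF_b\otimes\cO_K$. Its quotient by all odd elements is $\prod_uK[[\rho,\sigma,\varepsilon]]$, by Propositions \ref{prop-blocks} and \ref{prop-spec}.

Consider the even derivation $\vartheta=\delta-\sum\pm a_j\partial_j$, where the sign is the parity of $a_j$. The hypothesis and the Leibniz rule give $\gen{\vartheta f}=-\sum\partial_j\gen{a_jf}-\gen{cf}$ for all $f\in\cT\widehat\otimes\cO_K$. This vanishes on $\mathcal I$. Applying it to $ff'$ shows that $\vartheta\mathcal I\subset\mathcal I$. An even derivation preserves the ideal generated by odd elements and kills idempotents. So $\vartheta$ preserves $\ker\chi_u$, and we apply this to $f-\chi_u(f)$.
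\end{proof}

\begin{prop}\label{prop-label}
With zero background, $\chi_u(\tau_k(1))=\tI_k(u)$. The eigenline of the class $(\bfm,J)$ lies in $\overline{\cF}{}^\bfm$.
\end{prop}

\begin{proof}
Let $K_0\subset K$ be the algebraic closure of $\CC(G_4,G_6)$, and let $\mathsf d$ be a derivation of $K$ over $K_0$ with $\mathsf dG_2=1$. Oberdieck and Pixton \cite[Corollary 2]{OPix} prove that the connected series of $Y$ are quasi-modular, except for the unmarked series with $g=1$, $b=0$. They also prove the holomorphic anomaly equation: applying $\frac{d}{dG_2}$ amounts to inserting the diagonal of $\PP^1$ at two new markings, and adding the terms in which one $\tau_k(\gamma)$ is replaced by $-2(\int\gamma)\tau_{k+1}(1)$. We remove the new markings by the string and divisor equations. This gives $\mathsf d\gen f=\gen{\delta f}+c\gen f$ with $c\in K$ and
$$\delta\tau_k(\gamma)=2b\,\tau_{k-1}(\gamma)-2\left(\textstyle\int\gamma\right)\tau_{k+1}(1),\qquad\tau_{-1}=0.$$
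By Lemma \ref{lem-der}, $\mathsf dI_k=2bI_{k-1}-2\chi_u(\tau_{k+1}(1))$.

The locus \eqref{eq-sol} is defined over $K_0$. At a $K_0$-point we have $\mathsf dP(x-x_i)=2$, so $\mathsf du=2b$ and $\mathsf dh_k(u)=2b\,h_{k-1}(u)$. Comparing with Lemma \ref{lem-flows} gives $\mathsf dI_k=2bI_{k-1}-2\tI_{k+1}$. So the first claim holds at $K_0$-points, the case $k=0$ being $\tI_0=b$. The $I_k$ take finitely many values, so the class is constant on each component of the locus. As $K_0$-points are Zariski dense, the claim holds everywhere.

If the eigenline lies in $\overline{\cF}{}^{\bfm'}$, Propositions \ref{prop-blocks} and \ref{prop-classes} now give
$$\kappa_k\sum m'_ww^{2k+1}=\kappa'_k\sum m_ww^{2k+1}.$$
The case $b=1$ shows that $\kappa'_k=\kappa_k$. Hence $\bfm'=\bfm$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Combine \eqref{eq-trace} with Propositions \ref{prop-blocks}, \ref{prop-classes}, \ref{prop-spec} and \ref{prop-label}. When the odd variables vanish, we get
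\begin{equation}\label{eq-even}
Z^S=\sum_{[u]}y^{r(u)}q^{b(u)}\exp\sum_k\left(t_k\chi_u(\tau_k(\pt))+\tilde t_k\chi_u(\tau_k(1))\right).
\end{equation}
With zero background this is Theorem A.
\end{proof}

\section{The full potential}\label{sec-full}

\subsection{Odd classes}

\begin{prop}\label{prop-odd}
There are series $\cW_u\in K[[\rho,\sigma,\varepsilon]]$ with $\chi_u(\tau_k(\pt))=\partial\cW_u/\partial\sigma_k$ and $\chi_u(\tau_k(1))=\partial\cW_u/\partial\rho_k$. They satisfy the last formula of Theorem B.
\end{prop}

\begin{proof}
List the $\brho_k$ and $\bsig_k$ as $x_j+\alpha x_j^\alpha+\beta x_j^\beta+\sfe\,x_j^\sfe$, and consider a fixed coefficient of $Z^S$ in $q$.

Degenerate $S$ to the normal cone of a fiber $E$, and send the insertions of the variables $x^\sfe$ to the new component. The coefficient becomes $\ell(e^{\mathsf T}\Omega)$, where the linear form $\ell$ does not depend on $x^\sfe$. If $[E]$ is a proper multiple of $\sfe$, the degree and the variables are rescaled here, which does not affect the argument. The push-forward $H^1(E,\QQ)\to H^3(S,\QQ)$ is zero, since $M$ has no coinvariants. By Lemma \ref{lem-cyclic}, $\ell$ therefore vanishes on the images of the odd $T_k(\gamma)$, and factors through $\bigoplus\overline{\cF}{}^\bfm$. By Proposition \ref{prop-spec}, our coefficient is a finite sum
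$$\sum_\chi Z_\chi(x,x^\alpha,x^\beta)\exp\sum_jx_j^\sfe\chi_j(x),$$
with exponents which are distinct at zero background.

The curve $F$ acts on $S$ with finite stabilizers. The virtual class, the $\psi$-classes and the Hodge classes are pulled back from the quotient of the moduli space by $F$; see \cite[Section 3.2]{Bl}. So the invariants vanish on the contraction of any class of $S^n$ with $H_1(F)$. These contractions are $\frac{\partial}{\partial\alpha}$ and $\frac{\partial}{\partial\beta}$. Thus $Z^S$ is killed by
$$\sum_j\left(x_j^\alpha\frac{\partial}{\partial x_j}-x_j^\sfe\frac{\partial}{\partial x_j^\beta}\right)\quad\text{and}\quad\sum_j\left(x_j^\beta\frac{\partial}{\partial x_j}+x_j^\sfe\frac{\partial}{\partial x_j^\alpha}\right).$$
Separating the exponentials and taking the terms linear in $x^\sfe$, we get
$$\frac{\partial Z_\chi}{\partial x_j^\beta}=\sum_ix_i^\alpha\frac{\partial\chi_j}{\partial x_i}Z_\chi,\qquad\frac{\partial Z_\chi}{\partial x_j^\alpha}=-\sum_ix_i^\beta\frac{\partial\chi_j}{\partial x_i}Z_\chi.$$
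These equations determine $Z_\chi$ from its value at $x^\alpha=x^\beta=0$. By \eqref{eq-even}, this value is $y^{r(u)}$ for $\chi=\chi_u$ and $0$ for any other exponent. Since $y\neq0$, the compatibility of the two equations gives $\partial\chi_j/\partial x_i=\partial\chi_i/\partial x_j$ for $\chi=\chi_u$. So $\cW_u$ exists. The series $\exp\int_S\sff\cdot\cW_u(\brho,\bsig;\varepsilon)$ has the same exponent and is killed by the same two operators, which proves the formula.
\end{proof}

\subsection{Dependence on the background}
Fix a class $[u]$ and define $(A,B)$ by \eqref{eq-AB}, with the series $\cW_u$ just constructed. Write
$$A=\sum_{m\in\ZZ}A_me_{m-1},\qquad B=\sum_{m\in\ZZ}B_me_m.$$
For fixed $\varepsilon$, these pairs form a formal manifold $\cL_\varepsilon$ with coordinates $(\rho,\sigma)$. We test it on points over Artin $K$-algebras with finitely many non-zero, nilpotent coordinates. By Propositions \ref{prop-spec} and \ref{prop-label}, the origin of $\cL_0$ is $(A_u,B_u)$.

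We use three known equations for the partition function $Z^Y$. Let $x_{\gamma,m}$ be the descendant variables for a homogeneous basis $\gamma$ of $H^*(Y)$, with the dilaton shift, and let $\gamma^\vee$ be the dual basis. Given numbers $\nu_\gamma(m)$, set, up to signs in the terms with odd classes,
$$\mathsf L_n(\nu)=\sum_\gamma\sum_{m\geqslant0}\nu_\gamma(m)\,x_{\gamma,m}\partial_{\gamma,m+n}+\frac12\sum_\gamma\sum_{k=0}^{n-1}(-1)^{k+1}\nu_\gamma(-k-1)\,\partial_{\gamma^\vee,k}\partial_{\gamma,n-k-1}.$$
\begin{itemize}
\item \emph{Virasoro constraints.} For $n\geqslant-1$, take $\nu_\gamma(m)=\prod_{i=0}^n(m+i+d_\gamma-\frac12)$, where $\gamma\in H^{d_\gamma,*}(Y)$. Then $Z^Y$ is killed by the sum of $\mathsf L_n(\nu)$, the standard terms involving multiplication by $c_1(Y)$, a constant if $n=0$, and half the Poincar\'e form in the $x_{\gamma,0}$ if $n=-1$. The Virasoro constraints hold for $\tE$ by \cite{OP2}, hence for $Y$ by \cite{CGT}; see also \cite{Ts,OAI}.
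\item \emph{Hodge equations} \cite{FP}. The operator $\frac{\partial}{\partial\varepsilon_l}+\frac{B_{2l}}{(2l)!}\mathsf L_{2l-1}(1)$ kills $Z^Y$.
\item \emph{The divisor equation} for the pull-back of $\pt\in H^2(\tE)$.
\end{itemize}

\begin{lem}\label{lem-tangent}
We have $\cL_\varepsilon=\Delta\cL_0$. For all $n\geqslant0$, the vectors $\zeta^n\partial_\zeta(A,B)$ and $\zeta^n(DA,DB-A)$ are tangent to $\cL_0$ at $(A,B)$.
\end{lem}

\begin{proof}
\textbf{Step 1: Virasoro and Hodge equations.} Choose a basis consisting of classes pulled back from $\tE$ and classes supported on a fiber. Duality exchanges the two kinds. So each second-order term of $\mathsf L_n(\nu)$ is a derivative in the background combined with one insertion from $\cT$, and all three equations have the shape required in Lemma \ref{lem-der}. Since $c_1(Y)$ is supported on a fiber, the terms involving it only contribute to $c$.

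Consider the vector field on the space of $(\rho,\sigma)$ given by
$$\dot\rho_j=\nu_1(j-n)A_{j-n},\qquad\dot\sigma_j=\nu_\sff(j-n)B_{j-n},$$
where $\sfe$ and $\sff$ denote the two divisor classes of $Y$. In the Virasoro case, Lemma \ref{lem-der} says that it sends $\chi_u(\tau_k(\pt))$ to $-\nu_\pt(k)\chi_u(\tau_{k+n}(\pt))$, and $\chi_u(\tau_k(1))$ to $-\nu_\sfe(k)\chi_u(\tau_{k+n}(1))$. For $k+n=-1$, these values are replaced by $-\rho_0$ and $-\sigma_0$. Since
$$\zeta^{n+1}\partial_\zeta e_m=\prod_{i=0}^n\left(m+i+\tfrac12\right)e_{m+n},$$
this says exactly that the vector field sends $(A,B)$ to $\zeta^{n+1}\partial_\zeta(A,B)$.

In the Hodge case, the same computation shows that $\left(\frac{\partial}{\partial\varepsilon_l}-\frac{B_{2l}}{(2l)!}\mathsf z^{2l-1}\right)(A,B)$ is tangent to $\cL_\varepsilon$. Hence $\cL_\varepsilon=\Delta\cL_0$.

\textbf{Step 2: the divisor equation.} Let $\partial_*=\frac{\partial}{\partial\sigma_0}-\sum\rho_{k+1}\frac{\partial}{\partial\sigma_k}$. Lemma \ref{lem-der} shows that $\partial_*-D$ kills $\chi_u(\tau_k(\pt))$. It sends $\chi_u(\tau_k(1))$ to $\chi_u(\tau_{k-1}(\pt))$, or to $\rho_0$ if $k=0$. This reads $\partial_*(A,B)=(DA,DB-A)$. If the coordinates of the point depend on $p$, then $D(A,B)$ only changes by a tangent vector.

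\textbf{Step 3: multiplication by $\zeta$.} The coefficient of $\zeta^{-1}$ in $e_me_{-m-2}$ is $(-1)^{m+1}/4$. So the coefficient of $\zeta^{-1}$ in the $2$-form $dA\wedge dB$ is a symplectic form, for which $\cL_0$, being the graph of $d\cW_u$, is Lagrangian. Take the Lie derivative of its vanishing along the tangent field $\zeta^2\partial_\zeta$. We find that the coefficient of $\zeta^{-1}$ in $\zeta\,dA\wedge dB$ also vanishes on $\cL_0$. So $\zeta$ times a tangent vector is orthogonal to the tangent space, and is therefore tangent.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\Theta$ and $\Sigma$ be polynomials with nilpotent coefficients killed by $D$. By Lemma \ref{lem-tangent}, the flows of $\Sigma\cdot(DA,DB-A)$ and of nilpotent polynomial vector fields in $\zeta$ preserve $\cL_0$. Applying them to $(A_u,B_u)$, and then applying $\Delta$, shows that \eqref{eq-param} lies on $\cL_\varepsilon$. This is an identity of power series in the coefficients of $\Theta$ and $\Sigma$.

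To first order, $\Theta=\zeta^n$ changes $\rho_n$ by a non-zero constant, and $\Sigma=\zeta^n$ changes $\sigma_n$ by a non-zero constant. Apart from this, they only change coordinates of index less than $n$. So $(\Theta,\Sigma)\mapsto(\rho,\sigma)$ is invertible. Together with Proposition \ref{prop-odd}, this proves the theorem.
\end{proof}

\subsection{Explicit computations}

\begin{expl}
In degree $1$ the only class is $u=P$, with
$$I_0=DG_2,\qquad\tI_1=2G_2,\qquad\tI_2=2G_2^2+\tfrac16G_4.$$
The classes of degree $b$ with one gap are the sums of the translates of $P$ over a subgroup of order $b$. They correspond to the factorizations $b=wm$ together with a root $p'$ of $p'^m=p^w$, and $I_k(u)$ is $w^{2k+4}I_k(P)$ evaluated at $p'$. The first class with two gaps is the Lam\'e potential $3P$, for which $I_0=9DG_2$. So \eqref{eq-Fg} gives
\begin{align*}
e^{F_1^S}&=1+yq+3yq^2+(4y+y^2)q^3+\cdots,\\
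F_2^Se^{F_1^S}&=DG_2\cdot\left(yq+12yq^2+(36y+9y^2)q^3+\cdots\right).
\end{align*}
This agrees with the formula $F_2^S=DG_2\sum_{w,h}(2-\tr M^h)w^3q^{wh}$ of \cite{Bl}.
\end{expl}

\begin{expl}
To first order in $\varepsilon_1$, the Hodge and divisor equations of Lemma \ref{lem-tangent} replace $I_0(u)$ by
$$I_0(u)+\frac{\varepsilon_1}{12}D\left(\tI_2(u)+b(u)I_0(u)\right).$$
For $u=P$ we have $\tI_2+I_0=G_4$, so that
$$\sum_a\gen{\lambda_1;\pt}^S_{3,a\sfe+\sff}\,p^a=\frac y{12}DG_4.$$
This agrees with the last example of \cite{Bl}, up to the sign $(-1)^g$ which appears there.
\end{expl}

\end{document}
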